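\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,mathrsfs}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathfrak T}
\def\A{\mathfrak A}
\def\Ext{\mathfrak E}
\def\D{\mathcal D}
\def\G{\mathcal G}
\def\Ha{\mathcal H}
\def\K{\mathcal K}
\def\La{\mathcal L}
\def\Pa{\mathcal P}
\def\trb{\mathscr T}
\def\m{\mathfrak m}
\def\e{\mathsf e}
\def\eps{\varepsilon}
\def\cO{\overline\Omega}
\def\bH{\overline H{}}
\def\ang#1{\langle #1\rangle}
\def\set#1{\{#1\}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ran}{ran}
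\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sym}{\sigma\!\!\!\sigma}

\begin{document}

\title[Elliptic systems without the transmission property]{Boundary value problems for elliptic systems without the transmission property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a theory of boundary value problems for classical elliptic pseudodifferential systems that requires neither a transmission condition nor any hypothesis on the indicial roots. The roots may vary, branch, and cross every weight line. We determine exactly the boundary behavior of solutions with data in Sobolev spaces of any order; the coefficients lie in the spaces of variable order of Krainer and Mendoza. We prove that a boundary condition gives a Fredholm operator if and only if it satisfies a Shapiro-Lopatinskii condition, and that such boundary conditions always exist. We also construct a trace bundle of finite rank, a local trace map, and a pseudodifferential Calder\'on projector. For this last part, systems of small rank in odd dimensions may have to be enlarged by a trivial block.
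\end{abstract}

\maketitle

\section{Introduction}\label{sec-Introduction}

This paper treats boundary value problems for an arbitrary classical elliptic pseudodifferential system on a compact manifold with boundary. Its point of departure is the calculus of variable order of Krainer and Mendoza \cite{KM1}. That calculus was designed for boundary values whose exponents change from point to point, and was applied in \cite{KM3} to wedge differential operators of first order. We begin by explaining how the same phenomenon appears, in a more severe form, for nonlocal operators.

Let $X$ be a closed manifold, $\Omega\subset X$ a domain with smooth boundary $Y$ of dimension $q\geq1$, and $x$ a defining function that is positive in $\Omega$. Let $P$ be a classical elliptic pseudodifferential operator of real order $m$ between sections of vector bundles $E$, $F$ of rank $N$ over $X$. With $r^+$ denoting restriction to $\Omega$, the equation of interest is
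\begin{equation}\label{Equation}
r^+Pu=f,\qquad \operatorname{supp}u\subset\cO.
\end{equation}
Let $p_\pm$ be the values of the principal symbol at $\pm dx$, and put
\begin{equation}\label{Monodromy}
M=e^{i\pi m}p_-^{-1}p_+.
\end{equation}
The powers $x^\alpha$ that occur in solutions at $y\in Y$ are those for which $e^{2\pi i\alpha}$ is an eigenvalue of $M$ at $y$. We call these numbers $\alpha$ the indicial roots. A real number $t$ is critical at $y$ if $t-1/2$ is the real part of an indicial root. At such $t$ the model operator on the half-line fails to be Fredholm in Sobolev spaces of order $t$.

For differential operators $M=I$. The same holds in the calculus of Boutet de Monvel \cite{BdM}. The theory of H\"ormander and Grubb \cite{Gr1,Gr2} gives regularity of all orders and local boundary conditions under the $\mu$-transmission condition, which consists of $M=e^{2\pi i\mu}I$ and infinitely many further identities. The theory of Vishik and Eskin \cite{VE1,VE2,VE3,Es} and its later forms \cite{RS,CD,SS} need no transmission condition, but they need a Sobolev order or weight that is nowhere critical. Likewise, the trace bundles of \cite{KM2,KM3} are cut out by two lines free of indicial roots.

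Such lines need not exist. Let $Y=\R/2\pi\Z$, and let $M_\tau(y)$ be a homotopy in $GL_2(\C)$ from $I$ to $\diag(2e^{iy},e^{-iy})$. Substituting $\tau=\omega(x)(1+\xi/|(\eta,\xi)|)/2$, with a cut-off function $0\leq\omega\leq1$ and with $\eta,\xi$ dual to $y,x$, gives an elliptic symbol of order zero. The real parts of its indicial roots are $\pm y/2\pi+\Z$. Every number $t$, and even every continuous function $t(y)$, is critical somewhere. A root that is followed around $Y$ returns shifted by an integer, so no finite family of roots can be selected continuously. These properties persist under perturbation of the symbol. Our purpose is to show that there is nevertheless an elliptic theory for every $P$.

\medskip
The first task is to define boundary values. The endomorphism $M$ need not have a logarithm. In Section~\ref{sec-Monodromy} we show that it is still the monodromy of a smooth family of invertible functions of moderate growth, provided that it is homotopic to the identity. Ellipticity forces this if $\dim X$ is even, if $N=1$, or if $2N\geq\dim X$. In the remaining cases it holds after a trivial block has been added to $P$. After recalling in Section~\ref{sec-Tangential} the operator-valued calculus that we use, we obtain in Section~\ref{sec-Trace} a trace bundle of finite rank and a local, surjective trace map (Theorem~\ref{TraceTheorem}). In Section~\ref{sec-Calderon} we construct a Green operator and prove that the traces of null solutions form the range of a pseudodifferential projection (Theorem~\ref{CalderonTheorem}). This extends the reduction to the boundary of Calder\'on and Seeley \cite{Se} to \eqref{Equation}.

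The next two sections need no hypothesis besides ellipticity. Theorem~\ref{RegularityTheorem} in Section~\ref{sec-Regularity} describes exactly the tangentially regular solutions with $f\in H^{s-m}(\Omega)$, whether or not $s$ is critical. If $a$ is a suitable local solution of $e^{2\pi ia}=M$, such a solution consists of a remainder in an explicit space and terms beginning with $x^{a(y)+j}\varphi_j(y)$. The coefficient $\varphi_j$ ranges over precisely the space $H^{s-1/2-a-j}$ of \cite{KM1}. In Section~\ref{sec-Lopatinskii} we prove that a boundary condition gives a Fredholm operator if and only if its model problems on the half-line are uniquely solvable, and that every $P$ has such a condition (Theorem~\ref{LopatinskiiTheorem}).

Section~\ref{sec-VariableOrder} specializes to the case in which $a$ exists globally. There boundary conditions can be written in the calculus of \cite{KM1}. As an application we determine the solution spaces of the homogeneous and inhomogeneous Dirichlet problems for all strongly elliptic systems.

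Three comments on sources and scope are in order. First, asymptotic expansions with variable exponents are known when a noncritical order or weight is available, see \cite{Es,CD,SV}. Regularity in a limited range without the full transmission condition is treated in \cite{Gr3,DRSV}, and differential edge problems with constant roots in \cite{MV}. What is new here, to our knowledge, is the removal of all conditions on the roots, and the exact regularity in all orders when they branch. Second, we borrow the grouping of eigenvalues into clusters from \cite{KM1}, the use of support-preserving factors from Vishik and Eskin, the formal analysis at the conormal bundle from \cite[Section 18.2]{Ho}, and the device that makes the factors true pseudodifferential operators from Grubb, see \cite{Gr1}. Our spaces of formal solutions are analogous to the lattices of \cite{De}. Third, we work only with $L^2$-based spaces, we do not assert that the projector of Theorem~\ref{CalderonTheorem} has order zero, and we do not give an index formula.

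\section{Monodromy}\label{sec-Monodromy}

Fix a collar $Y\times(-1,1)$ with coordinates $z=(y,x)$ in which $\Omega$ is given by $x>0$, and identify $E$ and $F$ there with pull-backs from $Y$. Formula \eqref{Monodromy} defines $M(y,x)$ throughout the collar. A cut-off function is an element $\omega\in C_c^\infty(-1,1)$ equal to $1$ near $0$. We write $\dot H^t(\cO)$ for the elements of $H^t(X)$ supported in $\cO$, and usually omit bundles from the notation.

By \cite[Theorem 1.3]{Gr1} there is a classical elliptic operator of order $-m$, with principal symbol $e^{\pm i\pi m/2}$ at $\pm dx$ near $Y$, that preserves support in $X\setminus\Omega$ and induces isomorphisms $H^{t}(\Omega)\to H^{t+m}(\Omega)$ for all $t$. Composing $P$ with it on the left does not change $M$ near $Y$. \emph{We therefore assume $m=0$ until Corollary~\ref{Dirichlet}.} For general $m$ one only has to lower the order of the spaces containing $r^+Pu$ by $m$.

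Let $Z$ be a compact manifold, possibly with boundary. A smooth function $S(z,w)$ on $Z\times\C$, entire in $w$, is \emph{of type $<b$} if for some $b'<b$ each of its $z$-derivatives is $O(e^{b'|w|})$. We put
\begin{equation*}
(\vartheta S)(z,w)=S(z,w-2\pi i).
\end{equation*}

\begin{lemma}\label{SmallStep}
Let $M_\tau$, $0\leq\tau\leq1$, be a smooth family of automorphisms of a vector bundle of rank $N$ over $Z$, and let $b>0$. There is $\eps>0$ such that for $|\tau-\tau'|<\eps$ the equation
\begin{equation*}
(\vartheta S)M_\tau=M_{\tau'}S
\end{equation*}
has an invertible solution with $S$ and $S^{-1}$ of type $<b$.
\end{lemma}

\begin{proof}
Measure distances between nonzero complex numbers by the distance of their logarithms modulo $2\pi i\Z$, and fix $\varrho>0$ with $8N\varrho<\min(b,1)$. Call an endomorphism of the fiber over $z$ adapted if it has no component from a generalized eigenspace of $M_\tau(z)$ to one of $M_{\tau'}(z)$ when the two eigenvalues have distance at least $\varrho$. This is a linear condition.

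Given $(\tau_0,z_0)$, let $\pi_c(\tau,z)$ be the Riesz projections of $M_\tau(z)$ for small circles about the distinct eigenvalues of $M_{\tau_0}(z_0)$. For $\tau,\tau'$ near $\tau_0$ and $z$ near $z_0$, the sum $\sum_c\pi_c(\tau',z)\pi_c(\tau,z)$ is adapted and close to $I$. By compactness and a partition of unity, there is $\eps$ such that for $|\tau-\tau'|<\eps$ there is a smooth adapted $U$ on $Z$ with $\|U-I\|<1$.

Now fix $\tau,\tau'$ and $z_0$. Divide the union of the spectra of $M_\tau(z_0)$ and $M_{\tau'}(z_0)$ into the classes connected by steps of length at most $2\varrho$. Each class has diameter at most $4N\varrho$. Near $z_0$ the map $U$ is block diagonal with respect to the two corresponding spectral decompositions. Choose a branch of the logarithm near each class, let $2\pi ia$ and $2\pi ia'$ be the resulting logarithms of $M_\tau$ and $M_{\tau'}$, and set
\begin{equation*}
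S=e^{-wa'}Ue^{wa}.
\end{equation*}
This is smooth, invertible, and solves the equation. Each nonzero component of $U$ joins two eigenvalues whose chosen logarithms differ by less than $\varrho$, and a common change of branch does not affect the corresponding component of $S$. So $S$ is independent of the choices and is globally defined. On each block we may subtract a common scalar from $a$ and $a'$ so that both spectra lie in the open disc of radius $N\varrho$. Cauchy's formula then bounds the type of $S^{\pm1}$ by $2N\varrho$.
\end{proof}

Write $M_Y=M(\cdot,0)$. Theorems~\ref{TraceTheorem} and \ref{CalderonTheorem} will use the condition
\begin{equation}\label{NullHomotopic}
M_Y\text{ is homotopic to $I$ through automorphisms of }E|_Y.
\end{equation}

\begin{proposition}\label{FundamentalSolution}
\begin{enumerate}[(a)]
\item Condition \eqref{NullHomotopic} holds if $q$ is odd, if $N=1$, or if $2N>q$. In particular it always holds for the direct sum of $P$ and the identity of a trivial bundle of large rank.
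\item If \eqref{NullHomotopic} holds, there is an invertible $Q(y,w)$, with $Q^{\pm1}$ of finite type, such that $\vartheta Q=M_YQ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Wherever a $1$-form $\eta$ on $Y$ does not vanish,
\begin{equation*}
\sym(P)(y,0;\eta(y)\sin\tau,\cos\tau)^{-1}p_+(y,0),\qquad 0\leq\tau\leq\pi,
\end{equation*}
is a homotopy from $I$ to $M_Y$. For odd $q$ we can choose $\eta$ without zeros. For even $q$ we choose it with finitely many. By homotopy extension, $M_Y$ is then homotopic to an automorphism equal to $I$ outside finitely many disjoint balls. The remaining obstructions lie in $\pi_q(GL_N(\C))$. This group vanishes for $N=1$, and by Bott periodicity for $2N>q$. This proves (a). For (b), subdivide a smooth homotopy, apply Lemma~\ref{SmallStep} to each piece, and multiply the solutions.
\end{proof}

\section{Tangential operators}\label{sec-Tangential}

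Let $H^t$ denote the Sobolev space of vector-valued distributions on $\R$, $\dot H^t$ its subspace of elements supported in $x\geq0$, and $\bH^t$ the space of restrictions to $x>0$. On these spaces put $\kappa_\varrho v(x)=\varrho^{1/2}v(\varrho x)$, and let $\kappa_\varrho$ act trivially on finite-dimensional spaces. For two such spaces, $\T^\mu(H,H')$ is the class of pseudodifferential operators on $Y$ (or $\R^q$) with operator-valued symbols satisfying
\begin{equation*}
\|\kappa_{\ang\eta}^{-1}\,\partial_y^\alpha\partial_\eta^\beta b(y,\eta)\,\kappa_{\ang\eta}\|_{H\to H'}\leq C_{\alpha\beta}\ang\eta^{\mu-|\beta|+\delta|\alpha|}.
\end{equation*}
We call them \emph{tangential}. We take $\delta=0$ in this definition until Section~\ref{sec-Lopatinskii}, where a small $\delta>0$ is allowed. The usual theorems on compositions, adjoints, and asymptotic sums hold, see \cite{Sch,Kr}. In particular, the symbol of $\Op(b)\Op(c)-\Op(bc)$ is an oscillatory integral that involves only $\partial_\eta b$ and $\partial_yc$.

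Let $W^{s,t}$ be the space on $Y\times\R$ with the local norm
\begin{equation*}
\Big(\iint\ang\eta^{2s}\ang{\xi/\ang\eta}^{2t}|\hat u(\eta,\xi)|^2\,d\eta\,d\xi\Big)^{1/2},
\end{equation*}
and $\dot W^{s,t}$ the subspace of elements supported in $x\geq0$. We use the symbol $W^{s,t}$ also for restrictions to $x>0$, and write $W^{-\infty,t}$ and $W^{\infty,t}$ for the union and intersection over $s$. We refer to $t$ as the \emph{level}. Note that $W^{s,s}=H^s$. Elements of $\T^\mu(H^t,H^{t'})$ map $W^{s,t}$ continuously to $W^{s-\mu,t'}$. The same holds for the other spaces, with $H^s(Y)$ corresponding to a finite-dimensional space.

Conjugation by $\kappa_{\ang\eta}$ turns a symbol $p\in S^\mu_{1,0}$ on $\R^{q+1}$ into $p(y,x/\ang\eta,\eta,\ang\eta\xi)$. Hence $\Op(p)\in\T^\mu(H^t,H^{t-\mu})$ for every $t$. The mean value theorem in $\eta$ shows in addition that
\begin{equation}\label{ConormalGain}
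p\in S^0_{1,0},\quad p|_{\eta=0}\in S^{-1}_{1,0}\quad\implies\quad\Op(p)\in\T^0(H^t,H^{t+1}).
\end{equation}

We say that $T=\Op(b)\in\T^0(H,H')$ has the \emph{boundary symbol} $T_\wedge$ if
\begin{equation*}
\kappa_\varrho^{-1}b(y,\varrho\eta)\kappa_\varrho\to T_\wedge(y,\eta)\quad\text{as }\varrho\to\infty,
\end{equation*}
strongly together with the adjoints, and locally uniformly in $y$ and $\eta\neq0$. Boundary symbols are multiplicative and vanish for operators of negative order. They can be recovered by oscillatory testing: if $|\eta|=1$, $v\in H$, and $\chi\in C_c^\infty(\R^q)$, then $u_\varrho=\ang{D_y}^{-s}(e^{i\varrho y\eta}\chi\,\kappa_\varrho v)$ tends weakly to zero in the space of tangential order $s$, while
\begin{equation}\label{Test}
\|u_\varrho\|\to\|\chi v\|_{L^2(\R^q,H)},\qquad\|Tu_\varrho\|\to\|\chi\,T_\wedge(\cdot,\eta)v\|_{L^2(\R^q,H')}.
\end{equation}
The boundary symbol of $r^+P$ is the Wiener-Hopf operator
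\begin{equation*}
P_\wedge(y,\eta)=r^+\sym(P)(y,0;\eta,D_x):\dot H^t\to\bH^t.
\end{equation*}

Consider now bounded operators between spaces $\dot H^t(\cO)$ or $H^t(\Omega)$. Such an operator $A$ is \emph{residual} if $VAV'$ is bounded between the same spaces whenever each of $V,V'$ is either the identity or a differential operator along $Y$ with coefficients compactly supported in the collar. It is \emph{admissible} if it is the sum of a residual operator, an element of $\T^0$ with kernel compactly supported in the collar, and a pseudodifferential operator of order $0$ with kernel compactly supported in $\Omega\times\Omega$. For example, $r^+P$ is admissible. Commutators with $\partial_y$ preserve the last two classes, so the operators $V$ can be moved through them. It follows that admissible operators are closed under composition and adjoints, that they preserve smoothness in $y$ in the collar, and that the residual operators form an ideal.

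\begin{definition}
For $t\leq s$ let
\begin{equation*}
\D^s_t=\set{u\in\dot H^t(\cO):\omega u\in W^{s,t},\ r^+Pu\in H^s(\Omega)},\qquad\D^\infty=\bigcup_t\bigcap_s\D^s_t.
\end{equation*}
\end{definition}

The space $\D^s_t$ is a Hilbert space. Its elements belong to $H^s_{\mathrm{loc}}(\Omega)$ by ellipticity, so it does not depend on the cut-off function $\omega$.

\section{The trace bundle}\label{sec-Trace}

In this section we assume \eqref{NullHomotopic}. The functions introduced in the next paragraph do not depend on this and will be used again later.

For $\re\zeta\geq0$ put $\psi(\zeta)=\zeta+\exp(-\sqrt{1+\zeta})$. This function omits $(-\infty,0]$. Indeed, $\psi(\zeta)\leq0$ would force $|\zeta|\leq1/e$, and there $\re\psi>0$. Define
\begin{equation*}
w_+(\xi)=\log\psi(i\xi),\qquad w_-(\xi)=\log\psi(-i\xi)+i\pi.
\end{equation*}
Then $w_+$ extends holomorphically to the lower half-plane and $w_-$ to the upper one. Up to errors that decrease rapidly with all derivatives,
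\begin{equation}\label{Branches}
e^{w_\pm}=i\xi,\qquad w_+=w_-\ \text{ as }\xi\to+\infty,\qquad w_+=w_--2\pi i\ \text{ as }\xi\to-\infty.
\end{equation}

Let $\A$ consist of the formal series $A=\sum_{l\geq0}A_l(y,x,w,D_y)\zeta^{-l}$, where $A_l$ is a differential operator along $Y$ whose coefficients are of type $<b_l$, with $b_l-l\to-\infty$. It is closed under the product
\begin{equation*}
A\#B=\sum_{j\geq0}\frac1{j!}(\partial_\zeta^jA)(\partial_x^jB),\qquad\text{where }\partial_\zeta w=\zeta^{-1}.
\end{equation*}
The map $\vartheta$, acting on the coefficients, is an automorphism of $\A$.

Given $A\in\A$, truncate it at $l=L$, substitute $w=w_\pm(\xi)$ and $\zeta=e^{w_\pm(\xi)}$, quantize in $x$, and multiply on both sides by a cut-off function. Call the result $A_\pm$. This operator is differential in $y$. It is pseudodifferential in $x$, of an order that is bounded independently of $L$. By the Paley-Wiener theorem $A_\pm$ preserves support in $\pm x\geq0$; in particular $r^+A_-f$ depends only on $r^+f$.

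For operators depending on $L$ we write $A\equiv B$ if, for every $\nu$ and all large $L$, the difference belongs near $x=0$ to $\T^\mu(H^t,H^{t+\nu})$ for all $t$, with $\mu=\mu(\nu,L,t)$ finite. The composition formula in the variable $x$ gives $(A\#B)_\pm\equiv A_\pm B_\pm$.

\begin{proposition}\label{NormalForm}
After shrinking the collar, there are invertible $R,R'\in\A$ such that $PR_+\equiv R'_-$.
\end{proposition}

\begin{proof}
Expand the homogeneous components of the symbol of $P$ in Taylor series at $\eta=0$. For $\xi\to\pm\infty$ this gives series $P^\pm\in\A$ in $\zeta=i\xi$. They are independent of $w$ and have the leading terms $p_\pm$. They are globally defined, being the asymptotic expansions of $e^{-ix\xi}P(e^{ix\xi}\omega\,\cdot)$ on sections over $Y$. The remainder after $l$ terms is $O(\ang\eta^l\ang\xi^{-l})$, with the corresponding bounds for derivatives. So, in the sense of $\equiv$, $P$ is the pseudodifferential operator in $x$ with symbol $P^\pm$ for $\pm\xi$ large. By \eqref{Branches} it suffices to find an invertible $R$ with
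\begin{equation}\label{FormalEquation}
P^+\#R=P^-\#\vartheta R,
\end{equation}
and to let $R'$ be the common value.

Put $\mathcal M=(P^-)^{-1}\#P^+$, whose leading term is $M(y,x)$. With $Q$ from Proposition~\ref{FundamentalSolution}, the series $R=S\#Q$ solves \eqref{FormalEquation} if $(\vartheta S)M_Y=\mathcal M\#S$. Apply Lemma~\ref{SmallStep} to the family $M(y,\tau x)$. For small $|x|$ this gives a leading term $S_0$ with $S_0^{\pm1}$ of type $<1/4$. The other terms must satisfy
\begin{equation}\label{Recursion}
(\vartheta S_l)\circ M_Y-MS_l=F_l,
\end{equation}
where $F_l$ is linear in $S_0,\dots,S_{l-1}$ and their derivatives, with coefficients independent of $w$.

We solve \eqref{Recursion} inductively with type $<1/4$. The equation is linear over functions of $z$ acting on the left, so it suffices to work locally. By descending induction on the order in $D_y$, it suffices to solve $(\vartheta g)M_Y-Mg=h$ for matrix functions. The Borel transform $\tilde h$ of $h$ is holomorphic in $|\sigma|>b'$ for some $b'<1/4$, and
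\begin{equation*}
h(z,w)=\frac1{2\pi i}\int_{|\sigma|=b}e^{\sigma w}\tilde h(z,\sigma)\,d\sigma,\qquad b'<b<1/4.
\end{equation*}
For fixed $z$, the map $\ell_\sigma:g\mapsto e^{-2\pi i\sigma}gM_Y-Mg$ on matrices is invertible for $\sigma$ outside a discrete set. Locally in $z$ we can choose the circle to avoid that set. Replacing $\tilde h$ by $\ell_\sigma^{-1}\tilde h$ in the integral gives $g$.

Finally, $S$ is inverted by a Neumann series. The $l$-th coefficient of $S^{-1}$ is of type $<(2l+1)/4$, so $S^{-1}\in\A$.
\end{proof}

Let $n_0\geq0$ be an integer bounding the orders in $x$ of $R$, $R'$, and their inverses. Let $h_\alpha=x_+^\alpha/\Gamma(\alpha+1)$. This is an entire function of $\alpha$ with values in distributions. For negative integers $j$ one has $h_j=\delta_0^{(-j-1)}$, and for all integers $h_j\in H^t_{\mathrm{loc}}$ exactly when $t<j+1/2$.

Let $k\geq0$ be an integer. Suppose that, near $Y$, $u\in\dot W^{-\infty,t}$ and $r^+Pu\in W^{-\infty,k+n_0}$. Put $v=(R^{-1})_+u$ with $L$ large. It is supported in $x\geq0$. Since
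\begin{equation}\label{Intertwining}
(R^{-1})_+\equiv(R'^{-1})_-P,
\end{equation}
we have $r^+v\in W^{-\infty,k}$ near $Y$. The difference between $v$ and the extension of $r^+v$ by zero is supported on $Y$. Hence there is a unique finite sum such that, near $Y$,
\begin{equation}\label{TraceDefinition}
v-\sum_{j<k}\varphi_j(y)h_j(x)\in\dot W^{-\infty,k}.
\end{equation}
We define $\gamma_ju=\varphi_j$. Increasing a large $L$ changes $v$ by an element of $\dot W^{-\infty,k}$, so $\gamma_j$ does not depend on $L$ or $k$.

\begin{lemma}\label{TraceProperties}
\begin{enumerate}[(a)]
\item If $u$ vanishes near a point of $Y$, then so does $\gamma_ju$.
\item $\gamma_j=T_1+T_2r^+P$ with $T_1\in\T^\mu(\dot H^t,\C^N)$ and $T_2\in\T^\mu(\bH^{k+n_0},\C^N)$ for some $\mu$.
\item $\gamma_ju=0$ for $j\leq t-n_0-1$. Conversely, if $i\leq k$ and $\gamma_ju=0$ for all $j<i$, then $u$ has level $i-n_0$ near $Y$, with a finite loss in the tangential order.
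\item For $\varphi=(\varphi_j)_{-k\leq j<k}$ put $\Ext\varphi=R_+\sum\varphi_jh_j$. Given $\nu$, for large $L$ the operator $r^+P\Ext$ is the sum of an element of some $\T^\mu(\C^{2kN},\bH^\nu)$ and a smoothing operator. Moreover $\gamma_j\Ext\varphi=\varphi_j$ for $-k\leq j<k$, and $\gamma_j\Ext\varphi=0$ for $j<-k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $(R^{-1})_+$ is local in $y$ and pseudolocal in $x$. In the situation of (a), $v$ is therefore smooth in $x$ near the point, and being supported in $x\geq0$ it is flat there.

For $j\geq0$ we have $\varphi_j=\partial_x^jr^+v|_{x=0}$. For $j<0$, $\varphi_j$ is a constant multiple of the pairing in $x$ of $\omega x^{-j-1}$ with the part of $v$ supported on $Y$. Expressing $r^+v$ by means of \eqref{Intertwining} gives (b).

Part (c) follows from \eqref{TraceDefinition}, because $v$ has level $t-n_0$ and $R_+(R^{-1})_+\equiv I$. Part (d) follows from $PR_+\equiv R'_-$ and $(R^{-1})_+R_+\equiv I$, since $r^+h_j$ is the restriction of a smooth function.
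\end{proof}

\begin{theorem}[Trace Theorem]\label{TraceTheorem}
Assume \eqref{NullHomotopic}. The spaces
\begin{equation*}
\Ha_k=\set{u\in\D^\infty:\gamma_ju=0\text{ for }j<-k},\qquad k\in\Z,
\end{equation*}
increase with $k$. Their union is $\D^\infty$, and their intersection is the space of smooth sections supported in $\cO$. For $k\geq1$, with $\trb=\bigoplus_{-k\leq j<k}E|_Y$ and $\gamma=(\gamma_j)_{-k\leq j<k}$, the map $\gamma$ is local and the sequence
\begin{equation*}
0\to\Ha_{-k}\to\Ha_k\xrightarrow{\ \gamma\ }C^\infty(Y;\trb)\to0
\end{equation*}
is exact.
\end{theorem}

\begin{proof}
Only the surjectivity is not contained in Lemma~\ref{TraceProperties}. Let $\varphi$ be smooth, and write $\Ext_L$ to show the truncation. Then $d_L=\Ext_{L+1}\varphi-\Ext_L\varphi$ lies in $\dot H^{\nu_L}(\cO)$ with $\nu_L\to\infty$. Choose $g_L\in C_c^\infty(\Omega)$ within $2^{-L}$ of $d_L$ in that space. The sum $u=\Ext_1\varphi+\sum_L(d_L-g_L)$ differs from $\Ext_L\varphi$ by an element of $\dot H^\nu(\cO)$, where $\nu\to\infty$ with $L$. So $u\in\Ha_k$ and $\gamma u=\varphi$.
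\end{proof}

The spaces $\Ha_k$ depend on the choice of $R$. In contrast with \cite{KM2}, they are in general not obtained by selecting a set of indicial roots. This is why they can exist in the example of the introduction.

\section{The Green operator and the Calder\'on projector}\label{sec-Calderon}

The first two results of this section do not use \eqref{NullHomotopic}.

\begin{lemma}\label{ModelSurjective}
There is $t_0$ such that $P_\wedge(y,\eta):\dot H^t\to\bH^t$ is surjective whenever $\eta\neq0$, $t\leq t_0$, and $t$ is not critical at $y$.
\end{lemma}

\begin{proof}
The multipliers $(|\eta|\pm i\xi)^t$ transform $P_\wedge$ into a Wiener-Hopf operator on $L^2(\R_+)$. Its symbol is continuous and invertible on $\R$, with limits $e^{\mp i\pi t}p_\pm$ at $\pm\infty$. By the Gohberg-Krupnik criterion (see \cite{BS}), such an operator is Fredholm if and only if the segment joining the two limits consists of invertible matrices. Here this means that $e^{-2\pi it}M_Y(y)$ has no negative eigenvalue, that is, that $t$ is not critical.

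The cokernel is dual to the kernel of the adjoint Wiener-Hopf operator in $\dot H^{-t}$. For fixed $(y,\eta)$ these finite-dimensional kernels decrease as $t\to-\infty$, so they become constant. The limit is a finite-dimensional subspace of $H^\infty(\R)$ invariant under $\partial_x$, and is therefore zero. Surjectivity for a given $t$ is an open condition on $(y,\eta)$, and it implies that the adjoint kernels vanish for all smaller $t$. Compactness of $S^*Y$ and homogeneity finish the proof.
\end{proof}

\begin{theorem}[Green Operator]\label{GreenTheorem}
There are $t_-<t_+$ and an admissible operator $\G:H^{t_+}(\Omega)\to\dot H^{t_-}(\cO)$ such that
\begin{equation}\label{GreenIdentities}
r^+P\G=I-F_0,\qquad\G r^+P=I-F_1\ \text{ on }\dot H^{t_+}(\cO).
\end{equation}
Here $F_0$ and $F_1$ are residual and of finite rank, with ranges in $C^\infty(\cO)$ and $\bigcap_s\D^s_{t_-}$, respectively. For $s\geq t_+$, $\G$ maps $H^s(\Omega)$ continuously to $\D^s_{t_-}$. It has a boundary symbol, and $P_\wedge\G_\wedge=I$ on $\bH^{t_+}$, $\G_\wedge P_\wedge=I$ on $\dot H^{t_+}$.
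\end{theorem}

\begin{proof}
Fix $t\leq t_0$. We first construct a right inverse that loses $1/2$ in the level and nothing in the tangential order.

Given $y_i\in Y$, choose $t_i\in(t-1/2,t)$ not critical at $y_i$, and local coordinates and frames. The family $P_\wedge(y_i,\eta):\dot H^{t_i}\to\bH^{t_i}$ has a smooth right inverse $r_0(\eta)$ with $r_0(\varrho\eta)=\kappa_\varrho r_0(\eta)\kappa_\varrho^{-1}$: take the right inverse of minimal norm after the transformation to $L^2(\R_+)$ used above. In the full symbol of $P$ replace $z$ by $z_i+\eps h((z-z_i)/\eps)$, where $z_i=(y_i,0)$ and $h$ is a compactly supported smooth map equal to the identity near $0$. This does not change the symbol near $z_i$. Let $b(y,\eta):\dot H^{t_i}\to\bH^{t_i}$ be the resulting operator-valued symbol.

If $\eps$ is small and then $|\eta|$ is large, $\kappa_{|\eta|}^{-1}(br_0-I)\kappa_{|\eta|}$ has norm at most $1/2$. Thus $r=r_0(br_0)^{-1}$ is, for large $|\eta|$, a symbol of order $0$ with a boundary symbol, and $br=I$. Fix a large $\eta_0$ and a suitable excision function $\phi$, and put
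\begin{equation*}
r_i(y,\eta)=\phi(\eta)r(y,\eta)+(1-\phi(\eta))r(y,\eta_0).
\end{equation*}
The symbol $\partial_\eta b$ has order $-1$ and raises the level by $1$. Consequently $br_i-I$, which has compact support in $\eta$, raises the level by $1$, and
\begin{equation*}
\Op(b)\Op(r_i)-I\in\T^{-1}(\bH^{t_i},\bH^{t_i+1}).
\end{equation*}

Take a finite partition of unity $\chi_0+\sum\chi_i=1$ on $\cO$, with $\chi_0\in C_c^\infty(\Omega)$ and the other $\chi_i$ supported in the neighborhoods just found. Let $\tilde\chi_i=1$ near the support of $\chi_i$, with slightly larger support, and let $P^{(-1)}$ be a parametrix of $P$. Put
\begin{equation*}
G_0=\tilde\chi_0P^{(-1)}\chi_0+\sum_i\tilde\chi_i\Op(r_i)\chi_i:H^t(\Omega)\to\dot H^{t-1/2}(\cO).
\end{equation*}
Since $[P,\tilde\chi_i]$ has order $-1$, we get $r^+PG_0=I-K-K'$. Here $K\in\T^{-1}(\bH^t,\bH^{t+1/2})$ is supported in the collar, $K'$ is residual, and both are compact on $H^t(\Omega)$. Multiplying $G_0$ on the right by $I+T$, where $T\sim\sum_{j\geq1}K^j$, gives an admissible $G_1$ such that $r^+PG_1=I-K''$ with $K''$ residual and compact.

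The Fredholm operator $I-K''$ has a generalized inverse $V$, with $(I-K'')V=I-\Pi_0$ and $V(I-K'')=I-\Pi'$. We choose the finite rank projections so that $\Pi_0$ and the adjoint of $\Pi'$ have smooth ranges. Since $\Pi_0=\Pi_0K''$ and $\Pi'=K''\Pi'$, both are residual. So is
\begin{equation*}
V-I=-\Pi_0+K''(I-\Pi')+K''VK''.
\end{equation*}
Thus $G_r=G_1V$ is admissible, and $r^+PG_r=I-\Pi_0$.

Apply this construction to $P^\star$ and take adjoints. For a large $t_+$ we obtain an admissible $G_l:H^{t_+}(\Omega)\to\dot H^{t_+-1/2}(\cO)$ such that $G_lr^+P=I-\Pi_1$ on $\dot H^{t_+}(\cO)$, with $\Pi_1$ residual of finite rank. We may assume $t\leq t_+-1/2$. Put $t_-=t-1/2$ and
\begin{equation*}
\G=G_l+G_r(I-r^+PG_l).
\end{equation*}
Then \eqref{GreenIdentities} holds with $F_0=\Pi_0(I-r^+PG_l)$ and $F_1=(I-G_rr^+P)\Pi_1$. The elements of $\ran F_1$ are smooth in $y$, and $r^+PF_1=\Pi_0r^+P\Pi_1$ has smooth range. If $f\in H^s(\Omega)$, then $\omega\G f\in W^{s,t_-}$ by admissibility and $r^+P\G f\in H^s(\Omega)$ by \eqref{GreenIdentities}. The boundary symbols of $G_r$ and $G_l$ are a right and a left inverse of $P_\wedge$, so the same algebra gives the last assertion.
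\end{proof}

\begin{theorem}[Calder\'on Projector]\label{CalderonTheorem}
Assume \eqref{NullHomotopic}, let $k$ be sufficiently large, and let $\mathcal N$ be the kernel of $r^+P$ in $\Ha_k$.
\begin{enumerate}[(a)]
\item The range of $r^+P:\Ha_k\to C^\infty(\cO)$ has finite codimension, and the kernel of $\gamma|_{\mathcal N}$ has finite dimension.
\item There is a pseudodifferential projection $C$ in $C^\infty(Y;\trb)$ with range $\gamma\mathcal N$.
\item For any linear map $B:C^\infty(Y;\trb)\to\mathcal V$, the operator
\begin{equation*}
(r^+P,B\gamma):\Ha_k\to C^\infty(\cO)\oplus\mathcal V
\end{equation*}
has finite-dimensional kernel, respectively cokernel, if and only if $B:\ran C\to\mathcal V$ does.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $k\geq n_0+\max(t_+,-t_-,1)$. By Lemma~\ref{TraceProperties}(c), $\G$ maps $C^\infty(\cO)$ into $\Ha_k$, and $\Ha_{-k}\subset\dot H^{t_+}(\cO)$. So (a) follows from \eqref{GreenIdentities}. Part (c) is an algebraic consequence of (a) and (b).

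For (b), take $\Ext$ as in Lemma~\ref{TraceProperties}(d) with $\nu=k+n_0$, and put $U=(I-\G r^+P)\Ext$. Then $r^+PU=F_0r^+P\Ext$ is a smoothing operator of finite rank, and $U$ maps $C^\infty(Y;\trb)$ into $\Ha_k$. By Lemma~\ref{TraceProperties}(b), $\gamma U$ is a sum of compositions of tangential operators and of terms with a residual or smoothing factor. The latter are smoothing. So $\gamma U$ is a pseudodifferential operator on $Y$. Choose a smoothing projection $\Pi_2$ of finite rank with $r^+PU(I-\Pi_2)=0$. Then $C_1=\gamma U(I-\Pi_2)$ maps into $\gamma\mathcal N$.

If $u\in\mathcal N$, then $u-\Ext\gamma u\in\dot H^{t_+}(\cO)$ by Lemma~\ref{TraceProperties}. Applying $I-\G r^+P$ gives
\begin{equation*}
u-U\gamma u=F_1(u-\Ext\gamma u).
\end{equation*}
Hence $(I-C_1)\gamma\mathcal N$ is a finite-dimensional subspace of $\gamma\mathcal N$. Let $\Pi_3$ be a smoothing projection onto it. The operator $C=C_1+\Pi_3(I-C_1)$ maps into $\gamma\mathcal N$ and is the identity there.
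\end{proof}

\section{Boundary regularity}\label{sec-Regularity}

From now on \eqref{NullHomotopic} is not assumed. We recall from \cite{KM1} that for a smooth endomorphism $b$, the space $H^{s+b}$ is defined locally, in frames adapted to clusters of eigenvalues of $b$, by the condition that the operator with symbol $\ang{\,\cdot\,}^{s+b}$ map $u$ into $L^2$. An operator whose symbol $p$ satisfies $\ang{\,\cdot\,}^{b_2}p\ang{\,\cdot\,}^{-b_1}\in S^0_{1,\delta}$ maps $H^{s+b_1}$ to $H^{s+b_2}$. Elliptic operators of this class have parametrices in it. On a closed manifold there is an invertible operator $H^{s+b}\to H^s$ in the calculus whose twisted homogeneous principal symbol is the identity on the cosphere bundle.

Fix $z_0=(y_0,0)$, a number $t$ not critical at $y_0$, and $s>t$. Let $K$ be the integer part of $s-t$. Near $z_0$ there is a unique smooth $a(y,x)$ with
\begin{equation}\label{LocalLog}
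e^{2\pi ia}=M,\qquad\re\spec a\subset(t-1/2,t+1/2).
\end{equation}
The numbers that can replace $t$ in \eqref{LocalLog} at $z_0$ form an open interval, the \emph{gap} of $a(z_0)$. Let $\mathcal I$ be a compact interval in the gap with $t$ in its interior. Choose $\eps>0$ with $[t-\eps,t+\eps]\subset\mathcal I$ and $s<t+K+1-\eps$. Then choose $\delta>0$ so small that $\mathcal I+[-8\delta,8\delta]$ lies in the gap and
\begin{equation*}
8(K+2)\delta<\min(\eps,s-t).
\end{equation*}

Near $z_0$ choose a frame in which $a$ is block diagonal, the spectrum of the block $c$ staying within $\delta/4$ of an eigenvalue of $a(z_0)$ with real part $\alpha_c$. Extend $a$ to $\R^{q+1}$ with these properties, constant outside a compact set. For $b$ equal to $\pm a$ plus a constant define
\begin{equation*}
\Lambda_\pm^b=\Op\big(\ang\eta^{b(y,x)}e^{b(y,x)w_\pm(\xi/\ang\eta)}\big),\qquad\Lambda_0^b=\Op\big(\ang\eta^{b(y,0)}\big).
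\end{equation*}
By \eqref{Branches} the functions $\ang\eta e^{w_\pm(\xi/\ang\eta)}$ are elliptic symbols in $S^1_{1,0}(\R^{q+1})$. So $\Lambda_\pm^b$ is a pseudodifferential operator of variable order, and it preserves support in $\pm x\geq0$. We have $\Lambda_\pm^a:H^s\to H^{s-a}$ and $\Lambda_\pm^{-a}:H^{s-a}\to H^s$. The blocks of these two operators are also of type $(1,0)$, with orders $\alpha_c+\delta$ and $-\alpha_c+\delta$. Letting $Z$ stand for any block diagonal pseudodifferential operator of order $-1+2\delta$, we thus have $\Lambda_\pm^{b}\Lambda_\pm^{-b}=I+Z$.

At $\eta=0$ the symbol $e^{a(w_+-w_-)}$ tends rapidly to $I$ as $\xi\to+\infty$ and to $M^{-1}=p_+^{-1}p_-$ as $\xi\to-\infty$. Replace $P$ by $p_+^{-1}P$, and outside a neighborhood of $z_0$ by the operator with this symbol. Then \eqref{ConormalGain} gives
\begin{equation}\label{Factorization}
P=\Lambda_-^{-a}\Lambda_+^a+A,\qquad A\in\T^0(H^r,H^{r+1-2\delta})\text{ for all }r,
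\end{equation}
and $A$ has a boundary symbol.

Let $\theta$ be multiplication by the Heaviside function, $\ev$ restriction to $x=0$, and $\e\varphi=\omega(x\ang{D_y})\varphi$. These are tangential of orders $0$, $1/2$, and $-1/2$. The operator $\theta$ maps $H^r$ to $\dot H^r$ for $|r|<1/2$, and $\theta_1=\theta(I-\e\ev)$ does so for $1/2<r<3/2$.

Counting orders block by block loses a multiple of $\delta$ in both indices of $W^{s,r}$. The next lemma removes the loss in $s$.

\begin{lemma}\label{Cancellation}
For $r\in\mathcal I+[-4\delta,4\delta]$ the following operators belong to $\T^0$ between the indicated spaces and have boundary symbols:
\begin{align*}
N_a=\Lambda_+^{-a}\theta\Lambda_-^a&:\bH^r\to\dot H^{r-2\delta},&
N'_a=\Lambda_+^{-a}\theta_1\Lambda_-^a&:\bH^{r+1}\to\dot H^{r+1-2\delta},\\
\Lambda_+^{-a}\theta\e\Lambda_0^{a+1/2}&:\C^N\to\dot H^r,&
\Lambda_0^{-a-1/2}\ev\Lambda_-^a&:\bH^{r+1}\to\C^N,
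\end{align*}
and $\Lambda_-^{-a}\e\Lambda_0^{a+1/2}:\C^N\to H^\nu$ for every $\nu$.
\end{lemma}

\begin{proof}
Work in the block $c$. The levels are as stated because $|r-\alpha_c|+\delta<1/2$. Let $\m$ and $\m_0$ be multiplication by $\ang\eta^{a(y,x)}$ and $\ang\eta^{a(y,0)}$. These are operator-valued symbols of order $\alpha_c+\delta$, with inverses of order $-\alpha_c+\delta$. The operator-valued symbols of $\Lambda_-^a$ and $\Lambda_\pm^{-a}$ are $\m\beta$ and $\m^{-1}\beta_\pm$. Here $\beta$ and $\beta_\pm$ are the quantizations in $x$ of $e^{aw_-(\xi/\ang\eta)}$ and $e^{-aw_\pm(\xi/\ang\eta)}$; they have order $0$ and boundary symbols.

We compute modulo tangential order $-1+2\delta$, so the symbol of each composition is the product of the symbols. After conjugation by $\kappa_{\ang\eta}$, every $x$-derivative of $\m$ gains a factor $\ang\eta^{-1}$. Since $\m$ commutes with $a$ pointwise, $\m^{-1}\beta_\pm\m$ may be replaced by $\beta_\pm$. Further, $\theta\m=\m\theta$ and $\ev\m=\m_0\ev$. Finally, $(\m-\m_0)\e$ has order one less than $\m\e$, and its values are smooth functions vanishing at $x=0$. This lets us replace $\e\m_0$ by $\m\e$ and $\theta_1\m$ by $\m\theta_1$. In each of the five products the factors $\m$ and $\m_0$ now cancel.
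\end{proof}

Since $r^+\Lambda_-^{-a}\theta=r^+\Lambda_-^{-a}$, formula \eqref{Factorization} gives
\begin{equation}\label{Forward}
r^+P\Lambda_+^{-a}\theta v=r^+\big(\Lambda_-^{-a}v+\Lambda_-^{-a}Z\theta v+A\Lambda_+^{-a}\theta v\big).
\end{equation}
In the other direction, let $u\in\dot W^{s,r}$ with $r\in\mathcal I$, and let $r^+Pu=r^+f$. Apply $r^+\Lambda_-^a$ to \eqref{Factorization}, and use $\Lambda_+^au=\theta\Lambda_+^au$. The result is
\begin{equation}\label{Backward}
u=\Lambda_+^{-a}\theta v+Zu,\qquad v=\Lambda_-^a(f-Au)+Z\Lambda_+^au.
\end{equation}
Everything said so far holds also for $a+j$, $j\in\Z$, with all levels raised by $j$.

\begin{lemma}\label{Step}
Let $r\in\mathcal I$, $u\in\dot W^{s,r}$, and $r^+Pu=r^+f$ with $f\in W^{s,r+1}$. There is a unique distribution $\varphi=\gamma_au$ such that
\begin{equation}\label{LeadingTerm}
u-\omega\,h_{a(y,0)}(x)\varphi(y)\in W^{-\infty,r+1-4\delta}.
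\end{equation}
It depends locally on $u$, and
\begin{equation*}
\Lambda_0^{-a-1/2}\varphi\in H^s,\qquad u-\Lambda_+^{-a}\theta\e\varphi\in\dot W^{s,r+1-4\delta}.
\end{equation*}
Both quantities are obtained from $(u,f)$ by operators in $\T^0$ with boundary symbols. In particular $\varphi\in H^{s-1/2-a}$.
\end{lemma}

\begin{proof}
Put $g=f-Au\in W^{s,r+1-2\delta}$ and $\varphi=\ev v$, with $v$ from \eqref{Backward}. Then
\begin{align*}
\Lambda_0^{-a-1/2}\varphi&=\Lambda_0^{-a-1/2}\ev\Lambda_-^ag+\Lambda_0^{-a-1/2}\ev Z\Lambda_+^au,\\
u-\Lambda_+^{-a}\theta\e\varphi&=N_a'g+\Lambda_+^{-a}\theta_1Z\Lambda_+^au+Zu.
\end{align*}
Lemma~\ref{Cancellation} applies to the terms with $g$. The others have tangential order at most $-1+4\delta$ and the required levels.

If a finite tangential loss is allowed, then modulo terms smooth in $x$ we may replace $\theta\e\varphi$ by $\omega h_0\varphi$, and the symbol of $\Lambda_+^{-a}$ by $e^{-aw_+(\xi)}$. Replacing $a(y,x)$ by $a(y,0)$ causes an error with a factor $x$, which raises the level of these conormal distributions by $1$. As $h_a$ has the Fourier transform $(i\xi)^{-a-1}$ for $\xi\neq0$, we obtain \eqref{LeadingTerm}.

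Suppose that $\omega h_a\varphi$ has level $r+1-4\delta$ over an open subset of $\R^q$. Applying the multiplier $e^{a(y,0)w_+(\xi)}$ shows that $\omega h_0\varphi$ has a level greater than $1/2$ there, so $\varphi=0$ there. This proves uniqueness and locality.
\end{proof}

\begin{lemma}\label{Poisson}
Let $\chi_0$ be smooth, equal to $1$ near $z_0$, and of small support. There is an operator $\K_a$, with values supported near $z_0$, such that
\begin{equation*}
(\K_a-\chi_0\Lambda_+^{-a}\theta\e)\Lambda_0^{a+1/2}\in\T^0(\C^N,\dot H^{t+1-6\delta}),\qquad r^+P\K_a\Lambda_0^{a+1/2}\in\T^0(\C^N,\bH^s),
\end{equation*}
the latter modulo a smoothing operator. Both have boundary symbols. In particular $\K_a:H^{s-1/2-a}\to\D^s_t$, and $\gamma_a\K_a\varphi=\chi_0\varphi$.
\end{lemma}

\begin{proof}
Start with $\K^{(0)}=\chi_0\Lambda_+^{-a}\theta\e$. By \eqref{Forward} and Lemma~\ref{Cancellation}, and since $[P,\chi_0]$ has order $-1$, the operator $r^+P\K^{(0)}\Lambda_0^{a+1/2}$ has order $0$ and level $t+1-4\delta$. For the same reasons
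\begin{equation*}
r^+PN_{a+l}-I\in\T^0(\bH^{r+l},\bH^{r+l+1-4\delta}),\qquad r\in\mathcal I.
\end{equation*}
Define
\begin{equation*}
\K^{(l)}=\K^{(l-1)}-\chi_lN_{a+l}\chi'_l\,r^+P\K^{(l-1)},
\end{equation*}
where each of $\chi_0,\chi_1',\chi_1,\chi_2',\dots$ has small support and equals $1$ near the support of its predecessor. By induction, $r^+P\K^{(l)}\Lambda_0^{a+1/2}$ has order $0$ and level $t+(l+1)(1-4\delta)$, and the $l$-th correction has level $t+l(1-4\delta)-2\delta$. Since $t+(K+1)(1-4\delta)\geq s$, we can take $\K_a=\K^{(K)}$.
\end{proof}

\begin{theorem}[Boundary Regularity]\label{RegularityTheorem}
Let $t$ be not critical at $y_0$, let $s>t$, let $K$ be the integer part of $s-t$, and let $a$ be given by \eqref{LocalLog}. For a distribution $u$ supported in $\cO$ the following are equivalent:
\begin{enumerate}[(a)]
\item Near $z_0$, $u\in W^{s,t}$ and $r^+Pu\in H^s(\Omega)$.
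\item Near $z_0$,
\begin{equation*}
u=\sum_{j=0}^{K-1}\K_{a+j}\varphi_j+\Lambda_+^{-a-K}\theta v+u'
\end{equation*}
with $\varphi_j\in H^{s-1/2-a-j}(\R^q)$, $v\in H^{s-a-K}(\R^{q+1})$, and $u'\in\dot H^s(\cO)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (a), and put $u_0=u$. Suppose that, near $z_0$, $u_j\in\dot W^{s,t+j-6j\delta}$ and $r^+Pu_j\in H^s$. Let $\chi=1$ near $z_0$ have small support. Then $r^+P\chi u_j=r^+f_j$, where $f_j$ is the sum of an element of $H^s$ and of $[P,\chi]u_j$.

If $j<K$, then $s\geq t+j+1$, so Lemma~\ref{Step} applies to $\chi u_j$ and $a+j$. Put $\varphi_j=\gamma_{a+j}\chi u_j$ and $u_{j+1}=u_j-\K_{a+j}\varphi_j$. By Lemmas~\ref{Step} and \ref{Poisson}, $u_{j+1}$ satisfies the hypothesis for $j+1$.

If $j=K$, apply \eqref{Backward} to $\chi u_K$ and $a+K$. By the choice of $\delta$ we have $t+K+1-(6K+4)\delta\geq s$. Therefore $f_K$, $A\chi u_K$, and $Z\chi u_K$ lie in $H^s$, and the block $c$ of $Z\Lambda_+^{a+K}\chi u_K$ lies in $H^{s-K-\alpha_c+\delta}$. So $v\in H^{s-a-K}$, which proves (b).

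Conversely, $u'$ satisfies (a), and so does $\K_{a+j}\varphi_j$ by Lemma~\ref{Poisson}. Let $v\in H^{s-a-K}$ and $g=\Lambda_-^{-a-K}v\in H^s$. Then
\begin{equation*}
\Lambda_+^{-a-K}\theta v=N_{a+K}g+\Lambda_+^{-a-K}\theta Zv\in\dot W^{s,r+K-2\delta},\qquad r=\min(s-K,t+\eps).
\end{equation*}
This level is at least $t$, and at least $t+K-2\delta$. In \eqref{Forward} for $a+K$, the first term on the right is $g$, and the other two lie in $W^{s,t+K+1-4\delta}\subset H^s$. Thus (a) holds.
\end{proof}

\begin{remark}\label{GapRemark}
Condition (a) is unchanged if $t$ is replaced by another $t'<s$ in the gap of $a(z_0)$. To see this for $t'>t$, choose $\mathcal I$ to contain both numbers, and $\delta$ with $t'+4\delta\leq\min(s,t+1)$. After localization, \eqref{Backward} reads $u=N_a(f-Au)+\Lambda_+^{-a}\theta Z\Lambda_+^au+Zu$, and every term lies in $W^{s,t'}$.
\end{remark}

Nothing was assumed about the position of $s$ relative to the indicial roots. The term $\Lambda_+^{-a-K}\theta v$ accounts for the roots that cross the line $\re\alpha=s-1/2$.

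\section{The Shapiro-Lopatinskii condition}\label{sec-Lopatinskii}

Fix $s\geq t_++1$ and write $\D_t=\D^s_t$. The corresponding model space is
\begin{equation*}
\D_{\wedge,t}(y,\eta)=\set{v\in\dot H^t:P_\wedge(y,\eta)v\in\bH^s},\qquad(y,\eta)\in S^*Y.
\end{equation*}
We regard an element $u$ of $\D_t$ as having two components, namely $u$ at level $t$ and $r^+Pu$ at level $s$.

Consider a bounded operator $A$ between direct sums of spaces $\D_t$, $H^s(\Omega)$, and $H^s(Y;G)$, where $G$ is a vector bundle. We say that $A$ \emph{has a boundary symbol} if, for every cut-off function $\omega$, each component of $\omega A$ is obtained from the components of the argument, modulo a compact operator, by elements of $\T^0$ that have boundary symbols and kernels compactly supported in the collar. This property is preserved under composition, and $\G$ has it. We write $A_\wedge$ for the matrix of boundary symbols. If the domain of $A$ has no summand $\D_t$, then \eqref{Test} shows that $A_\wedge$ is determined by $A$. Identities between such operators therefore pass to their boundary symbols.

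When roots cross every line, the coefficients of Lemma~\ref{Step} do not fit together to sections of a bundle. They can still be recorded with some redundancy.

\begin{lemma}\label{Coefficients}
Let $t<t'\leq s-1$. There are a bundle $G$ and operators
\begin{equation*}
\beta:\D_t\to H^s(Y;G),\qquad\K:H^s(Y;G)\to\D_{t-1/2}
\end{equation*}
with boundary symbols, such that $\beta$ vanishes on $\D_{t'+1}$ and $I-\K\beta$ is an operator $\D_t\to\D_{t'}$ with a boundary symbol. Moreover, $I-\K_\wedge\beta_\wedge$ maps $\D_{\wedge,t}$ to $\D_{\wedge,t'}$.
\end{lemma}

\begin{proof}
We first raise the level by $1/2$. Cover $Y$ by finitely many neighborhoods as in Section~\ref{sec-Regularity}, with noncritical numbers $t_i\in(t-1/4,t)$, logarithms $a_i$, and $6\delta<1/4$. Let $\chi_i$ be supported in these neighborhoods, with $\sum\chi_i=1$ near $Y$. Extend each $a_i(\cdot,0)$ to an endomorphism of $Y\times\C^N$, and let $O_i:H^{s-1/2-a_i}\to H^s$ be an invertible operator as recalled in Section~\ref{sec-Regularity}. Lemma~\ref{Step} applies to $\chi_iu$ because $[P,\chi_i]$ has order $-1$. Put
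\begin{equation*}
\beta^1u=(O_i\gamma_{a_i}\chi_iu)_i,\qquad\K^1(\varphi_i)_i=\sum_i\K_{a_i}O_i^{-1}\varphi_i,
\end{equation*}
where the cut-offs in $\K_{a_i}$ equal $1$ near the support of $\chi_i$. Then
\begin{equation*}
u-\K^1\beta^1u=\sum_i(\chi_iu-\K_{a_i}\gamma_{a_i}\chi_iu)+\Big(1-\sum_i\chi_i\Big)u.
\end{equation*}
Lemmas~\ref{Step} and \ref{Poisson} express the first sum in the required way at level $t+1/2$. An interior parametrix expresses the last term by $r^+Pu$, with boundary symbol zero. By \eqref{LeadingTerm}, $\beta^1$ vanishes on $\D_{t+1}$.

The boundary symbols in these formulas are the operators that result when Section~\ref{sec-Regularity} is carried out for $P_\wedge(y,\eta)$ on the half-line, with constant $a$ and $Z=0$. So the formulas hold on $\D_{\wedge,t}$ as well.

Now apply the construction at level $t+1/2$ to $u-\K^1\beta^1u$, and continue until the level $t'$ is reached. Collecting the coefficients of all steps gives $\beta$ and $\K$.
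\end{proof}

Fix $t\leq t_--1$.

\begin{definition}\label{BoundaryCondition}
A \emph{boundary condition} is a projection $\Pa=I-UB$ in $\D_{t-1/2}$ whose range $\La$ satisfies $\dot H^s(\cO)\subset\La\subset\D_{t+1}$. Here
\begin{equation*}
B:\D_{t-1/2}\to H^s(Y;G'),\qquad U:H^s(Y;G')\to\D_{t''}
\end{equation*}
are operators with boundary symbols, for some bundle $G'$ and some $t''\leq t-1/2$, and $r^+PU$ is tangential modulo a compact operator. The model domain is
\begin{equation*}
\La_\wedge(y,\eta)=\set{v\in\D_{\wedge,t}(y,\eta):\Pa_\wedge(y,\eta)v=v}.
\end{equation*}
\end{definition}

The classical situation to keep in mind is that of a trace operator $B$ with a right inverse $U$, so that $\La=\ker B$. The requirement $\La\subset\D_{t+1}$ says that the condition suppresses the most singular terms allowed in $\D_{t-1/2}$. These are the terms whose number changes as roots cross the lowest level.

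\begin{theorem}[Fredholm Theorem]\label{LopatinskiiTheorem}
Let $P$ be any classical elliptic system.
\begin{enumerate}[(a)]
\item For a boundary condition with range $\La$, the operator $r^+P:\La\to H^s(\Omega)$ is Fredholm if and only if
\begin{equation}\label{Lopatinskii}
P_\wedge(y,\eta):\La_\wedge(y,\eta)\to\bH^s
\end{equation}
is bijective for all $(y,\eta)\in S^*Y$. More precisely, it has finite-dimensional kernel and closed range if and only if \eqref{Lopatinskii} is always injective, and its range has finite codimension if and only if \eqref{Lopatinskii} is always surjective.
\item There exists a boundary condition for which \eqref{Lopatinskii} is always bijective.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\beta$ and $\K$ from Lemma~\ref{Coefficients} with $t'=t_+$. Let $\mathcal X=H^s(\Omega)\oplus H^s(Y;G)$, let $\pi$ be the projection to the first summand, and define
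\begin{alignat*}{2}
J&:\mathcal X\to\D_{t-1/2},&\qquad J(f,\varphi)&=\G f+(I-\G r^+P)\K\varphi,\\
J'&:\D_t\to\mathcal X,&J'u&=(r^+Pu,\beta u).
\end{alignat*}
By \eqref{GreenIdentities}, $I-JJ'=F_1(I-\K\beta)$ and $r^+PJ-\pi$ have finite rank. In the same way $J_\wedge J'_\wedge=I$ on $\D_{\wedge,t}$. This shows in particular that $\La_\wedge$ is determined by $\Pa$.

The operator $\Pa$ has a boundary symbol as a map into $\D_{t''}$. Its range lies in $\D_{t+1}$, so Lemma~\ref{Coefficients} for the pair $t''<t$ shows that it has one as a map into $\D_t$. Hence $\Pi=J'\Pa J$ has a boundary symbol. From $\Pa\Pa J=\Pa J$ we see that $(\Pa J)_\wedge$ maps into $\La_\wedge$. Consequently $\Pi_\wedge$ is a projection, and $J'_\wedge$ maps $\La_\wedge$ bijectively onto its range. Under this bijection \eqref{Lopatinskii} becomes
\begin{equation}\label{ReducedModel}
\pi:\ran\Pi_\wedge\to\bH^s.
\end{equation}

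Call an operator left Fredholm if it has finite-dimensional kernel and closed range, that is, if it is bounded below modulo a compact term. We claim that $r^+P|_\La$ is left Fredholm if and only if the column $(I-\Pi,\pi)$ is so on $\mathcal X$. To pass from the column to $r^+P|_\La$, evaluate it on $J'u$ for $u\in\La$; on such elements $I-\Pi$ has finite rank. For the converse, write $\mathbf x\in\mathcal X$ as $(I-\Pi)\mathbf x+J'u$ with $u=\Pa J\mathbf x\in\La$, and note that $r^+Pu=\pi\Pi\mathbf x$.

The column is in turn left Fredholm exactly when
\begin{equation*}
A_1:H^s(Y;G)\to\mathcal X,\qquad A_1\varphi=(I-\Pi)(0,\varphi),
\end{equation*}
is. Modulo an operator of finite rank,
\begin{equation}\label{FirstRow}
\pi\Pi=\pi-(r^+PU)BJ,
\end{equation}
so $A_1$ is tangential modulo a compact operator. Its boundary symbol is injective exactly where \eqref{ReducedModel} is. If this symbol has a kernel at some point, \eqref{Test} with $\chi$ concentrated near that point shows that $A_1$ is not left Fredholm. If it is everywhere injective, compose the first component of $A_1$ with finitely many localized operators with symbols $f\mapsto\int(\kappa_{\ang\eta}^{-1}f)\,\bar g\,dx$, $g\in C_c^\infty(\R_+)$. By compactness of $S^*Y$ they can be chosen so that we obtain a pseudodifferential system on $Y$ with injective symbol. It has a left parametrix, so $A_1$ is left Fredholm.

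Next, the range of $\pi\Pi=r^+P\Pa J$ has finite codimension in $r^+P\La$. Write $V=r^+PU$ and $BJ=(B_1,B_2)$, and consider
\begin{equation*}
(f,\varphi',\varphi)\mapsto(f-V\varphi',\ \varphi'-B_1f-B_2\varphi).
\end{equation*}
Eliminating $\varphi'$ identifies its cokernel with that of the right-hand side of \eqref{FirstRow}. Eliminating $f$ identifies it with the cokernel of
\begin{equation*}
A_2(\varphi',\varphi)=(I-B_1V)\varphi'-B_2\varphi.
\end{equation*}
Modulo a compact operator, $A_2$ is a pseudodifferential system of order $0$ on $Y$ whose symbol has the radial limit $A_{2,\wedge}$. Its range thus has finite codimension if and only if $A_{2,\wedge}$ is everywhere surjective. The same eliminations, applied to boundary symbols, show that this is equivalent to the surjectivity of \eqref{ReducedModel}. This proves (a).

For (b), let $\Pi_0$ be a bounded projection of $H^s(\Omega)$ onto $\ker F_0$. Then $\Pa_0=\G\Pi_0r^+P$ is a projection in $\D_{t-1/2}$, its range lies in $\D_{t_-}$, and $r^+P$ maps this range bijectively onto $\ker F_0$. By \eqref{GreenIdentities}, $(I-\Pa_0)\dot H^s(\cO)$ is a finite-dimensional subspace of $\D_{t_-}$. With a bounded projection $\Pi_1$ onto it, put $\Pa=\Pa_0+\Pi_1(I-\Pa_0)$. This is a projection whose range lies between $\dot H^s(\cO)$ and $\D_{t+1}$, and $r^+P$ is Fredholm on that range.

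Now take $\beta$ and $\K$ from Lemma~\ref{Coefficients} for the pair $t-1/2<t_+$. Modulo an operator of finite rank,
\begin{equation*}
I-\Pa=(I-\G r^+P)\K\beta.
\end{equation*}
So we may take $B=\beta$ and $U=(I-\G r^+P)\K$, absorbing the finite rank term by enlarging the bundle. Then $r^+PU$ has finite rank. Thus $\Pa$ is a boundary condition, and \eqref{Lopatinskii} is bijective by (a).
\end{proof}

\section{Boundary values of variable order}\label{sec-VariableOrder}

Suppose that there is $a\in C^\infty(Y;\End(E))$ such that
\begin{equation}\label{GlobalLog}
e^{2\pi ia}=M_Y,\qquad|\re(\alpha-\alpha')|<1\ \text{ for all }\alpha,\alpha'\in\spec a(y),\ y\in Y.
\end{equation}
By Proposition~\ref{FundamentalSolution}(a) this is the case for all scalar operators. The eigenvalues may branch, and their variation along $Y$ is unrestricted. If $\re\spec(s-a)>-1/2$, let $\D^s(a)$ consist of the $u\in\bigcup_t\D^s_t$ that lie, near each $y\in Y$, in $W^{s,t}$ for a number $t<s$ in the gap of $a(y)$. By Remark~\ref{GapRemark} the choice of $t$ does not matter. Theorem~\ref{RegularityTheorem} describes this space explicitly.

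\begin{proposition}\label{ExactSequence}
Assume \eqref{GlobalLog} and $\re\spec(s-a)>1/2$. The leading coefficient defined by \eqref{LeadingTerm} gives a split exact sequence
\begin{equation*}
0\to\D^s(a+1)\to\D^s(a)\xrightarrow{\ \gamma_a\ }H^{s-1/2-a}(Y;E)\to0.
\end{equation*}
\end{proposition}

\begin{proof}
Near each point we can choose $t\leq s-1$ in the gap. By Lemma~\ref{Step} the local coefficients fit together, lie in the stated space, and vanish exactly on $\D^s(a+1)$. With a partition of unity $\chi_i$ on $Y$ and the local operators of Lemma~\ref{Poisson}, $\sum_i\K_a^{(i)}\chi_i$ is a right inverse.
\end{proof}

For large $s$, iterating the proposition gives a surjection
\begin{equation*}
\gamma^\sharp:\D^s(a-k)\to H^{s-1/2-\mathfrak a}(Y;\trb),\qquad\mathfrak a=\bigoplus_{-k\leq j<k}(a+j),
\end{equation*}
with kernel $\D^s(a+k)$ and a right inverse $\K^\sharp$. Let $\Pi\in\Psi^0_{1,\delta}(Y;(\trb,-\mathfrak a),(\trb,-\mathfrak a))$ be a projection with twisted homogeneous principal symbol, as in \cite[Section 8]{KM1}. Then the condition $\Pi\gamma^\sharp u=0$ falls under Definition~\ref{BoundaryCondition}. Indeed, choose $t$ with $\D^s(a-k)\subset\D_{t+1}$, adjoin enough further singular components for $\gamma^\sharp$ to be defined on $\D_{t-1/2}$, let $\Pi$ be the identity on these, and take $\Pa=I-\K^\sharp\Pi\gamma^\sharp$. The factors $\K^\sharp$ and $\Pi\gamma^\sharp$ have boundary symbols after order reduction. So Theorem~\ref{LopatinskiiTheorem} applies to these conditions.

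We conclude with the Dirichlet problem. Here the order $m$ is again arbitrary, and $r^+Pu\in H^{s-m}(\Omega)$ in the definition of $\D^s(a)$.

\begin{corollary}\label{Dirichlet}
Let $E=F$ be Hermitian and $\sym(P)+\sym(P)^\star>0$. Then
\begin{equation*}
a=\frac m2+\frac1{2\pi i}\operatorname{Log}(p_-^{-1}p_+)\big|_Y
\end{equation*}
satisfies \eqref{GlobalLog}. For every $s>m/2$,
\begin{equation*}
\set{u\in\dot H^{m/2}(\cO):r^+Pu\in H^{s-m}(\Omega)}=\D^s(a),
\end{equation*}
and the operators
\begin{align*}
r^+P&:\D^s(a)\to H^{s-m}(\Omega),\\
(r^+P,\gamma_{a-1})&:\D^s(a-1)\to H^{s-m}(\Omega)\oplus H^{s+1/2-a}(Y;E)
\end{align*}
are Fredholm of index zero.
\end{corollary}

\begin{proof}
The matrix $p_++\lambda p_-$ is invertible for $\lambda\geq0$, so the principal logarithm is defined and $m/2$ lies in the gap of $a(y)$ for every $y$. Hence \eqref{GlobalLog} holds and $\D^s(a)=\D^s_{m/2}$.

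Let $u\in\dot H^{m/2}(\cO)$ with $r^+Pu\in H^{s-m}(\Omega)$. We show that $\omega u\in W^{s,m/2}$. By interior regularity $r^+P\omega u\in H^{s-m}(\Omega)$. Suppose that $\omega u\in W^{r,m/2}$, as is the case for $r=m/2$, and let $r'=\min(r+1,s)$. Let $J_\eps$ be a bounded family of operators of order $r'-m/2$ on $Y$, with scalar principal symbols, that are smoothing for $\eps>0$ and tend to an elliptic operator. The commutators $[P,J_\eps]\omega$ are uniformly bounded from $W^{r,m/2}$ to $H^{-m/2}$. So $r^+PJ_\eps\omega u$ is bounded in $H^{-m/2}(\Omega)$, while $J_\eps\omega u$ is bounded in $H^{m/2-1}$. G{\aa}rding's inequality bounds $J_\eps\omega u$ in $H^{m/2}$. Thus $\omega u\in W^{r',m/2}$, and finitely many steps give the claim.

By G{\aa}rding's inequality, $r^+P:\dot H^{m/2}(\cO)\to H^{-m/2}(\Omega)$ is Fredholm of index zero. The space $\D^s(a)$ is the preimage of the dense subspace $H^{s-m}(\Omega)$, so the first operator has the same kernel, and a cokernel of the same dimension. The assertion about the second follows from Proposition~\ref{ExactSequence} for $a-1$.
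\end{proof}

For scalar operators with the $\mu$-transmission property, the corollary corresponds to the $L^2$ case of \cite[Theorems 2 and 3]{Gr1}.

\end{document}
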